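\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3.2cm,vmargin=3.5cm]{geometry}
\usepackage{amsfonts,amssymb,mathrsfs,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\D{\mathbb{D}}
\newcommand\B{\mathbb{B}}
\newcommand\Ascr{\mathscr{A}}
\newcommand\Cscr{\mathscr{C}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\di{\partial}
\newcommand\ol{\overline}

\begin{document}

\begin{center}
{\bf\LARGE Knotted minimal surfaces in the four-ball\\[1mm] with prescribed complex structure}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

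\vspace*{6mm}

\begin{quote}
{\small
\noindent{\bf Abstract}\hspace*{1mm}
We determine which pairs consisting of a knot type and a complex structure are realized by compact orientable minimal surfaces embedded in the closed unit ball of $\R^4$ with boundary on the sphere. An embedding of a compact bordered Riemann surface is isotopic to a conformal minimal one if and only if it is ribbon (see Theorem \ref{th:main}). Thus the complex structure is never an obstruction, however the surface is knotted. We also show that every holomorphic function on such a surface is a limit of conformal minimal embeddings into $\R^4$ (see Theorem \ref{th:flat}).

\smallskip
\noindent{\bf Keywords}\hspace*{1mm} Riemann surfaces, conformal minimal embeddings, ribbon surfaces, braided surfaces.

\smallskip
\noindent{\bf MSC (2020):}\hspace*{1mm} 53A10; 30F15, 32E30, 57K45.}
\end{quote}

\section{Introduction}\label{sec:intro}

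An embedded minimal surface carries two basic invariants: its complex structure, and the way it is knotted in the ambient space. It is natural to ask which values they can take, and whether they can be prescribed independently.

In $\R^n$ with $n\ge5$, general position removes double points. This is how Alarc\'on, Forstneri\v c, and L\'opez \cite{AFL} turned conformal minimal immersions of arbitrary open or bordered Riemann surfaces into embeddings. In $\R^4$ double points are stable and surfaces knot in many ways. The aim of this paper is to answer the above question completely for compact orientable surfaces in the unit ball $\B\subset\R^4$.

Let $M$ be a compact bordered Riemann surface. An embedding $e\colon M\to\ol\B$ of class $\Cscr^1$ is {\em neat} if $e^{-1}(b\B)=bM$ and $e$ is transverse to $b\B$. Two neat embeddings are {\em isotopic} if they are joined by a path of neat embeddings which is continuous in the $\Cscr^1$ topology. A neat embedding is {\em ribbon} if it is isotopic to a smooth one, $e$, for which $|e|^2$ is a Morse function with no local maximum in the interior $\mathring M$. This notion does not involve the complex structure of $M$. Here is our main result.

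\begin{theorem}\label{th:main}
Let $M$ be a compact bordered Riemann surface and let $r\ge2$ be an integer. A neat embedding $M\to\ol\B$ is isotopic to a neat conformal minimal embedding of class $\Cscr^r(M)$ if and only if it is ribbon.
\end{theorem}

The isotopy is one of maps from $M$. Hence the complex structure is prescribed together with its marking, and the boundary of the minimal surface lies exactly on the sphere.

Recall that the {\em ribbon genus} of a knot in $b\B$ is the least genus of an orientable ribbon surface which it bounds.

\begin{corollary}\label{cor:knots}
Every compact bordered Riemann surface $M$ admits a conformal minimal embedding into $\ol\B$ which maps $\mathring M$ properly into $\B$. If $bM$ is connected, then a given knot type occurs as the boundary of a neat conformal minimal embedding of $M$ if and only if its ribbon genus is at most the genus of $M$.
\end{corollary}

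In particular, the hypothesis of \cite[Problem 1.4]{AFL}, that $M$ admits a conformal minimal embedding into $\R^4$, is always satisfied.

The density theorem \cite[Theorem 4.1]{AFL} fails in $\R^4$ for surfaces with transverse double points. Our second result shows that it does hold for maps into a plane, although these are typically many-to-one.

\begin{theorem}\label{th:flat}
Let $M$ be a compact bordered Riemann surface and let $r\ge2$. If $f\colon M\to\C$ is of class $\Cscr^r$ and holomorphic in $\mathring M$, then $(f,0)\colon M\to\C^2=\R^4$ is a limit in $\Cscr^r(M)$ of conformal minimal embeddings.
\end{theorem}

We now compare Theorem \ref{th:main} with earlier work. The link between ribbon and minimal surfaces is due to Hass \cite{Hass}, who characterized ribbon knots as the knot types bounding an embedded minimal disc in $\B$. The necessity of the ribbon condition is his observation. For discs there is no conformal modulus to control.

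In the opposite direction, Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez \cite{ADFL} constructed complete proper conformal minimal immersions of any bordered Riemann surface into convex domains. These are embeddings in dimensions $n\ge5$.

Complex curves provide embedded minimal surfaces in $\R^4$, but they are restricted on both counts. Their boundary links are quasipositive (Boileau and Orevkov \cite{BO}). Moreover, holomorphic embeddings into $\C^2$ have been constructed only for special complex structures; see \v Cerne and Forstneri\v c \cite{CF} and Forstneri\v c and Wold \cite{FW}.

The closest analytic result is the theorem of Alarc\'on and L\'opez \cite{AL}, by which every open Riemann surface has a proper harmonic embedding into $\R^4$. Their maps are not required to be conformal, and their knot type is not prescribed.

The scope of our results should be stated plainly. They do not give proper minimal embeddings into the whole of $\R^4$, which are asked for in \cite[Problem 1.3]{AFL}. Nor do they settle the Forster--Bell--Narasimhan conjecture on holomorphic embeddings into $\C^2$, even for bordered surfaces. Our last step shrinks two coordinates by a small factor, and this uses compactness. The natural noncompact question is the following.

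\begin{problem}
Let $M$ be an open Riemann surface. Is every proper ribbon embedding $M\to\R^4$ isotopic to a proper conformal minimal embedding?
\end{problem}

The proof of Theorem \ref{th:main} starts from Rudolph's theorem \cite{Rud}, which presents a ribbon surface as the image of a map $(F,w)$ with $F$ a branched covering of a disc. Usually this covering is not holomorphic for the given structure on $M$. We make it holomorphic near a spine of $M$ and approximate it there by a holomorphic covering defined on all of $M$. We have no control over the many new sheets and branch points. An Euler characteristic count shows, however, that they are attached in the pattern of a tree, so they can be added without changing the knot type.

Next we make $w$ harmonic. Approximation near a graph in the base goes back to Rudolph \cite{RudAlg}. The device of extending the two real components of $w$ in turn is taken from \cite{AL}; we give a short version suited to our setting. Finally, we replace $w$ by $\epsilon w$. The defect of conformality is then of order $\epsilon^2$. One application of the implicit function theorem removes it and puts the boundary on the sphere. The linearized equation is a Riemann--Hilbert problem, as in \cite{CF}.

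Section \ref{sec:prelim} contains the notation and the results that we quote. The holomorphic covering is constructed in Section \ref{sec:cover}, the harmonic map in Section \ref{sec:harmonic}, and the minimal surface in Section \ref{sec:minimal}. The results stated above are deduced in Section \ref{sec:proofs}.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Bordered Riemann surfaces}
Throughout, $M$ is a connected compact Riemann surface of genus $g$ with $m\ge1$ boundary curves, and
\[
	l=2g+m-1
\]
is the rank of $H_1(M;\mathbb Z)$. We regard $M$ as a domain with real analytic boundary in an open Riemann surface. We write $\Oscr(M)$ for the functions holomorphic near $M$, and $\Re\Oscr(M)$ for their real parts. Fix $0<\alpha<1$. The space $\Ascr^{r,\alpha}(M)$ consists of the functions of class $\Cscr^{r,\alpha}(M)$ which are holomorphic in $\mathring M$. The unit disc is $\D$, and a {\em disc} $\Delta$ is a smoothly bounded closed topological disc in $\C$.

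A compact set $E$ in an open Riemann surface $R$ is {\em Runge} if $R\setminus E$ has no relatively compact component. Preimages of Runge sets under proper holomorphic maps are Runge. Part (a) of the next theorem is due to Bishop \cite{Bishop}, the interpolation being a standard finite dimensional correction. Part (b) is a special case of \cite[Theorem 3.7.2]{F}.

\begin{theorem}\label{th:Mergelyan}
Let $E\subset R$ be a compact Runge set.
\begin{itemize}
\item[\rm(a)] Every continuous function on $E$ which is holomorphic in $\mathring E$ is a uniform limit of holomorphic functions on $R$. These can be chosen to have the same $1$-jets as the given function at finitely many given points of $\mathring E$.
\item[\rm(b)] Suppose that $E$ is a union of disjoint closed discs and of disjoint smooth arcs attached transversely to them. Then every smooth map from $R$ to a complex manifold which is holomorphic near the discs is a limit in $\Cscr^1(E)$ of maps holomorphic near $E$.
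\end{itemize}
\end{theorem}

We also need the solution of the linear Riemann--Hilbert problem (Koppelman \cite{Kop}; see also \cite{CF}).

\begin{theorem}\label{th:RH}
Let $A\colon bM\to\C\setminus\{0\}$ be smooth, with total winding number at least $l$. Then for every $r\ge1$ the operator
\[
	\Ascr^{r,\alpha}(M)\to\Cscr^{r,\alpha}(bM,\R),\qquad \varphi\mapsto\Re(\ol A\varphi),
\]
is surjective and has finite dimensional kernel.
\end{theorem}

We identify $\R^4$ with $\C^2$. An immersion $(Z,W)\colon M\to\C^2$ is conformal and minimal if and only if $Z$ and $W$ are harmonic and
\begin{equation}\label{eq:null}
	\di Z\,\di\ol Z+\di W\,\di\ol W=0 .
\end{equation}

\subsection{Isotopy classes}
The map
\begin{equation}\label{eq:Theta}
	\Theta(z,w)=\frac{(z,w)}{\sqrt{1+|w|^2}}
\end{equation}
is a diffeomorphism from $\ol\D\times\C$ onto $\ol\B$ minus the circle $\{z=0,\ |w|=1\}$.

A {\em core} of $M$ is either $M$ itself or a smooth compact subsurface $K\subset\mathring M$ such that $M\setminus\mathring K$ is a collar of $bM$. Let $K$ be a core and let $(F,w)\colon K\to\Delta\times\C$ be a neat embedding. Choose an orientation preserving diffeomorphism $\psi\colon\Delta\to\ol\D$ and a diffeomorphism $\kappa\colon M\to K$ obtained by shrinking along the collar. We denote by
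\[
	[F,w]
\]
the isotopy class of $\Theta\circ(\psi\circ F,w)\circ\kappa\colon M\to\ol\B$. It does not depend on these choices, and it is constant under continuous deformations of $K,\Delta,F,w$ within such data.

\subsection{Coverings and their lifts}
\begin{definition}\label{def:lift}
A {\em simple covering} is a smooth map $F\colon K\to\Delta$ with $F^{-1}(b\Delta)=bK$ which has the following properties. It is an orientation preserving local diffeomorphism off finitely many interior {\em critical points}. Near each critical point $q$ it has the form $F=F(q)+\zeta^2$ in a smooth oriented coordinate $\zeta$. Its critical values are distinct.

Let $E\subset\Delta$ be a compact set whose interior contains the critical values. A smooth function $w\colon K\to\C$ is a {\em lift of $F$ over $E$} if it is injective on each fibre $F^{-1}(z)$, $z\in E$, and $dw$ is invertible at each critical point of $F$. When $E=\Delta$ we simply say that $w$ is a {\em lift}. This means precisely that $(F,w)$ is an embedding.
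\end{definition}

\begin{lemma}\label{lem:lifts}
Let $F\colon K\to\Delta$ be a simple covering.
\begin{itemize}
\item[\rm(a)] Let $w$ be a lift over $E$. Suppose that $w'$ is sufficiently close to $w$ uniformly on $F^{-1}(E)$, and in $\Cscr^1$ on a given neighborhood of the critical points. Then all the functions $(1-t)w+tw'$, $0\le t\le1$, are lifts over a common neighborhood of $E$.
\item[\rm(b)] If $w$ is a lift and $\Delta'\subset\mathring\Delta$ is a disc whose interior contains the critical values, then restriction to $F^{-1}(\Delta')$ does not change $[F,w]$.
\item[\rm(c)] Every lift is homotopic through lifts to one which equals $w(q)+\zeta$ or $w(q)+\bar\zeta$ near each critical point $q$, and is constant near every other point of $F^{-1}(F(q))$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Near a critical point we have $|w(\zeta)-w(-\zeta)|\ge c|\zeta|$ with $c>0$, and such a bound survives $\Cscr^1$-small perturbations. The remaining pairs of distinct points in a common fibre over $E$ form a compact set.

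(b) Shrink $\Delta$ to $\Delta'$ through discs whose boundaries avoid the critical values.

(c) By (a), small local changes make $w$ constant near the regular points of $F^{-1}(F(q))$, and equal to $w(q)+L\zeta$ near $q$, with $L$ an invertible real linear map. Join $L$ to the identity or to conjugation by a path $L_s$ of invertible maps. On a small disc around $q$ use $w(q)+L_{s(|\zeta|)}\zeta$ with a suitable cut-off function $s$. This function still separates $\zeta$ from $-\zeta$.
\end{proof}

The image of $(F,w)$ is a {\em braided surface}. We recall its description by bands. Let $F$ have degree $n$ and $k$ critical values. Choose a regular value $z_0$, number the points over it, and join $z_0$ to the critical values by arcs which meet only at $z_0$ and are listed in cyclic order. The monodromy of $F$ along these arcs is a sequence of transpositions $\tau_1,\dots,\tau_k$. A {\em band} is a conjugate of $\sigma_1^{\pm1}$ in the braid group $B_n$. The braid monodromy of a lift is a sequence of bands $\beta_1,\dots,\beta_k$ with permutations $\tau_1,\dots,\tau_k$. For $i<j$ the {\em embedded band}
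\[
	\sigma_{i,j}=(\sigma_i\cdots\sigma_{j-2})\,\sigma_{j-1}\,(\sigma_i\cdots\sigma_{j-2})^{-1}
\]
has permutation $(i\,j)$. The following facts are due to Rudolph \cite{Rud}; see also \cite{RudSurvey} and \cite[Chapters 16, 17]{Kamada}.

\begin{theorem}\label{th:Rudolph}
\begin{itemize}
\item[\rm(a)] Every ribbon embedding of $M$ lies in a class $[F,w]$, where $F\colon M\to\ol\D$ is a smooth simple covering and $w$ is a lift.
\item[\rm(b)] Every sequence of bands with permutations $\tau_1,\dots,\tau_k$ is the braid monodromy of a lift $w$ of $F$.
\item[\rm(c)] The class $[F,w]$ is obtained by pushing into $\B$ the interior of a ribbon immersed surface $S(\beta_1,\dots,\beta_k)\subset b\B$. This surface consists of $n$ parallel discs, corresponding to the sheets of $F$, and $k$ disjoint half-twisted strips, corresponding to the critical points. The strip of a band in $B_d\subset B_n$ avoids the discs numbered $d+1,\dots,n$. The strip of $\sigma_{i,j}$ joins the edges of the discs $i$ and $j$ and meets the rest of the surface nowhere else.
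\end{itemize}
\end{theorem}

In (a) the covering can be taken to preserve the given orientation of $M$, because $(z,w)\mapsto(\bar z,\bar w)$ is a rotation of $\R^4$.

Finally, a {\em chain} for $F$ is a contractible set $T\subset\mathring\Delta$ made of small disjoint round discs, one centred at each critical value, and of disjoint smooth arcs joining consecutive discs transversely. (If there is no critical value, $T$ is one small disc.) A chain has a basis of neighborhoods which are discs.

\section{Holomorphic coverings in a given isotopy class}\label{sec:cover}

In this section we prove that Theorem \ref{th:Rudolph}(a) holds with a covering which is holomorphic for the given complex structure.

\begin{proposition}\label{prop:cover}
Every ribbon embedding of $M$ lies in a class $[F,w]$, where $F\colon M\to\ol\D$ is a holomorphic simple covering of degree at least $l$ and $w$ is a lift of $F$.
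\end{proposition}

We need two lemmas. The first is a version of Carath\'eodory's approximation theorem by finite Blaschke products. Its first step is classical; compare Heins \cite{Heins}.

\begin{lemma}\label{lem:inner}
Every $f\in\Oscr(M)$ with $|f|<1$ on $M$ is a limit, uniformly on compacts in $\mathring M$, of holomorphic simple coverings $M\to\ol\D$ of degree at least $l$.
\end{lemma}

\begin{proof}
{\em Step 1: Approximation by coverings.}
The function $G=(1+f)/(1-f)$ has positive real part on $M$. Write
\[
	\Re G(x)=\int_{bM}P(x,\xi)\,d\mu(\xi),
\]
where $P$ is the Poisson kernel and $\mu$ is a measure with positive density. Let $\pi(\xi)\in\R^l$ be the vector of periods of the harmonic conjugate of $P(\cdot,\xi)$. It depends continuously on $\xi$, and $\int\pi\,d\mu=0$.

Divide $bM$ into arcs of length less than $1/\nu$. The $\mu$-average of $\pi$ over each arc lies in the convex hull of the values of $\pi$ on it. We can therefore replace $\mu$ on each arc by a finitely supported positive measure with the same mass and the same integral of $\pi$. The resulting measures $\mu_\nu$ converge weakly to $\mu$.

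The Poisson integral of $\mu_\nu$ has a single valued conjugate, so it is the real part of a holomorphic function $G_\nu$ on $\mathring M$. After normalizing imaginary parts we have $G_\nu\to G$ on compacts. By reflection, $G_\nu$ extends meromorphically across $bM$. It has simple poles at the atoms of $\mu_\nu$ and is purely imaginary elsewhere on $bM$. Hence
\[
	F_\nu=\frac{G_\nu-1}{G_\nu+1}
\]
is a holomorphic branched covering $M\to\ol\D$, and $F_\nu\to f$. By the Hopf lemma $F_\nu$ has no critical point on $bM$. Its degree is the number of atoms, which tends to infinity.

\smallskip\noindent
{\em Step 2: Making the covering simple.}
Let $F$ be such a covering, of degree $d\ge l+2$. By Theorem \ref{th:RH} and the implicit function theorem, the functions in $\Ascr^{1,\alpha}(M)$ near $F$ which have modulus one on $bM$ form a manifold. They extend across $bM$ by reflection. The tangent space at $F$ is
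\[
	\mathcal T=\{\varphi:\Re(\ol F\varphi)=0\text{ on }bM\}.
\]

Let $p\in\Oscr(M)$ have exactly two zeros in $M$, counted with multiplicity, both in $\mathring M$. The winding number of $F\bar p$ is $d-2\ge l$. Hence, for every $\varphi_0\in\Oscr(M)$, Theorem \ref{th:RH} gives $\varphi_1$ with $\varphi_0+p\varphi_1\in\mathcal T$. So an element of $\mathcal T$ can have any given values at two interior points, or any given $1$-jet at one interior point.

Suppose that $dF$ has a zero of order $\nu\ge2$ at $q$. Choose $\varphi\in\mathcal T$ with $d\varphi(q)\ne0$, and a curve $F_t=F+t\varphi+O(t^2)$ in the manifold. For small $t\neq0$, Rouch\'e's theorem shows that $q$ splits into $\nu$ simple zeros of $dF_t$. After finitely many such steps all zeros are simple.

If two of them, $q_1$ and $q_2$, have the same image, choose instead $\varphi(q_1)\ne\varphi(q_2)$. The two critical values move with velocities $\varphi(q_1)$ and $\varphi(q_2)$, so they separate. The properties already achieved are open. Thus finitely many arbitrarily small perturbations make $F$ simple.
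\end{proof}

The second lemma shows that the sheets created by this approximation do no harm.

\begin{lemma}\label{lem:tree}
Let $F\colon M\to\ol\D$ be a simple covering and let $\Delta\subset\D$ be a disc. Suppose that a component $K$ of $F^{-1}(\Delta)$ is a core of $M$, and that $F|_K\colon K\to\Delta$ is a simple covering with a lift $w_1$. Then $F$ has a lift $w$ with $[F,w]=[F|_K,w_1]$.
\end{lemma}

\begin{proof}
The critical values of $F$ are distinct. By Lemma \ref{lem:lifts}(b) we may therefore shrink $\Delta$ so that it contains the critical values of $F|_K$ and no others. Let $n$ and $d$ be the degrees of $F$ and $F|_K$. Then
\[
	F^{-1}(\Delta)=K\sqcup E_{d+1}\sqcup\dots\sqcup E_n,
\]
where each $E_j$ is mapped diffeomorphically onto $\Delta$.

Let $k$ be the number of critical values in $\Delta$ and let $s$ be the number outside. The Riemann--Hurwitz formula gives $\chi(K)=d-k$ and $\chi(M)=n-k-s$. Since $K$ is a core, these numbers are equal. Hence
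\begin{equation}\label{eq:count}
	s=n-d .
\end{equation}

Take $z_0\in b\Delta$ and number the points over it so that the first $d$ lie in $K$. Choose the arcs to the first $k$ critical values inside $\Delta$, and those to the other $s$ outside $\Delta$. Form a graph with vertices $K,E_{d+1},\dots,E_n$, in which each of the last $s$ transpositions gives an edge joining the components that contain its two sheets. This graph is connected because $M$ is. By \eqref{eq:count} it has one edge fewer than it has vertices, so it is a tree.

Let $\beta_1,\dots,\beta_k\in B_d\subset B_n$ be the braid monodromy of $w_1$. To each of the remaining transpositions $(i\,j)$ assign the embedded band $\sigma_{i,j}$. Theorem \ref{th:Rudolph}(b) gives a lift $w$ of $F$ with these $k+s$ bands.

By Theorem \ref{th:Rudolph}(c), the surface $S(\beta_1,\dots,\beta_{k+s})$ is the union of $S(\beta_1,\dots,\beta_k)$, of $s$ further discs, and of $s$ further strips. The added discs and strips contain no self-intersection points of the surface, and they are attached according to the tree.

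If $s>0$, the tree has a leaf other than $K$. This is a disc with a single strip attached. Shrink the disc and then its strip within themselves, back to the edge where the strip begins. This is an isotopy of ribbon immersions. Repeating it $s$ times leaves $S(\beta_1,\dots,\beta_k)$. The whole isotopy is stationary on a spine of $K$, so it also respects the parametrization by $M$. Pushing it into $\B$ gives $[F,w]=[F|_K,w_1]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $J$ be the complex structure of $M$. By Theorem \ref{th:Rudolph}(a), the given embedding lies in a class $[F_0,w_0]$. There is a smooth complex structure $J_0$ on $M$, with the same orientation as $J$, for which $F_0$ is holomorphic. Let $T$ be a chain for $F_0$ and set $E=F_0^{-1}(T)$. This is a Runge set in $(\mathring M,J_0)$.

If the discs of $T$ are small, there is a diffeomorphism of $M$, isotopic to the identity, which is holomorphic from $J_0$ to $J$ near the discs of $E$. Use Theorem \ref{th:Mergelyan}(b) to approximate it in $\Cscr^1(E)$ by a map $j$ which is holomorphic from $J_0$ to $J$ near $E$. Then $j$ is injective on $E$ and has nonzero derivative there. Hence it is biholomorphic on a neighborhood of $E$.

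Choose discs $\Delta\Subset\Delta^+$ containing $T$ in their interior, so thin that $F_0^{-1}(\Delta^+)$ lies in this neighborhood. The restriction of $j$ to $F_0^{-1}(\Delta^+)$ is isotopic to the inclusion: this is so on the spine $E$, and $j$ preserves orientation. Set
\[
	K^+=j\big(F_0^{-1}(\Delta^+)\big),\qquad F_1=F_0\circ j^{-1},\qquad w_1=w_0\circ j^{-1}.
\]
Then $K^+$ is a core, $F_1\colon K^+\to\Delta^+$ is a simple covering which is holomorphic for $J$, and $[F_1,w_1]=[F_0,w_0]$ by Lemma \ref{lem:lifts}(b).

A core is Runge. So we can approximate $F_1$ on $K^+$ by some $f\in\Oscr(M)$. Choose $\rho>\max_M|f|$ with $\Delta\subset\rho\D$. Lemma \ref{lem:inner}, applied to $f/\rho$, gives a holomorphic simple covering $F\colon M\to\ol\D$ of degree at least $l$ such that $\rho F$ is as close to $F_1$ on $K^+$ as we wish.

Put $G_t=(1-t)F_1+t\rho F$ and $K_t=K^+\cap G_t^{-1}(\Delta)$ for $0\le t\le1$. If the approximation is close enough, the $K_t$ are cores in the interior of $K^+$, and
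\[
	(G_t,w_1)\colon K_t\to\Delta\times\C
\]
is a continuous family of neat embeddings. Thus $K_1$ is a component of $F^{-1}(\rho^{-1}\Delta)$, the function $w_1$ is a lift of $F|_{K_1}$, and $[F|_{K_1},w_1]=[F_0,w_0]$. Lemma \ref{lem:tree} completes the proof.
\end{proof}

\section{Harmonic lifts}\label{sec:harmonic}

We now keep the covering fixed and make the lift harmonic.

\begin{proposition}\label{prop:harmonic}
Let $F\colon M\to\ol\D$ be a holomorphic simple covering with a lift $w_0$. Then there are $a,b\in\Oscr(M)$ with the following properties:
\begin{itemize}
\item[\rm(i)] $w=a+\bar b$ is a lift of $F$, and $[F,w]=[F,w_0]$;
\item[\rm(ii)] at each critical point of $F$, exactly one of $da$ and $db$ vanishes.
\end{itemize}
\end{proposition}

\begin{proof}
By reflection, $F$ extends to a proper holomorphic map from an open Riemann surface $R\supset M$ onto a disc slightly larger than $\D$. If a compact set $E\subset\ol\D$ has connected complement in $\C$, then $F^{-1}(E)$ is Runge in $R$.

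Every approximation below is made by Theorem \ref{th:Mergelyan}(a) on a set of this form. To approximate a real function, we write it as the real part of a continuous function holomorphic in the interior of the set. We always preserve the $1$-jets at the critical points of $F$. Near those points, uniform approximation implies $\Cscr^1$ approximation, so Lemma \ref{lem:lifts}(a) applies. We say that a function {\em separates over} a set if it is injective on each fibre of $F$ over that set.

\smallskip\noindent
{\em Step 1: A neighborhood of a chain.}
Normalize $w_0$ as in Lemma \ref{lem:lifts}(c), using holomorphic coordinates $\zeta$. Take a chain $T$ with discs so small that $w_0$ is holomorphic or antiholomorphic on each component lying over them. Approximate $w_0$ on $F^{-1}(T)$ by a function $w_1$ whose real and imaginary parts belong to $\Re\Oscr(M)$. By Lemma \ref{lem:lifts}(a), there is a disc $\Delta\subset\D$, with $T\subset\mathring\Delta$, over which $w_0$ and $w_1$ are homotopic through lifts.

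The covering $F$ is unbranched over the annulus $\ol\D\setminus\mathring\Delta$. We identify this annulus smoothly with $b\Delta\times[0,1]$, so that $b\Delta$ corresponds to $b\Delta\times\{0\}$. It remains to extend the lift across it.

\smallskip\noindent
{\em Step 2: Choice of coordinates in the fibre.}
The pairs $(x,y)$ of distinct points with $F(x)=F(y)\in b\Delta$ form a compact $1$-manifold. Sending such a pair to the real line spanned by $w_1(x)-w_1(y)$ defines a smooth map to $\mathbb{RP}^1$. Choose a real linear form $\lambda_2$ on $\C$ whose kernel is a regular value of this map. Then $v=\lambda_2\circ w_1$ separates over $b\Delta\setminus A$ for some finite set $A$, which we may take to be nonempty.

Only finitely many lines arise from pairs over $A$. Choose a real linear form $\lambda_1$, independent of $\lambda_2$, whose kernel is none of them. Then $u=\lambda_1\circ w_1$ separates over $A$. We use $(\lambda_1,\lambda_2)$ as coordinates on $\C$, so that $w_1=(u,v)$ with $u,v\in\Re\Oscr(M)$.

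\smallskip\noindent
{\em Step 3: The first component along segments.}
Restrict $u$ to $F^{-1}(\Delta)$ and extend it as a constant along each arc lying over a segment $\{z\}\times[0,1]$, $z\in A$. Approximate the result by $u_1\in\Re\Oscr(M)$. Then $u_1$ separates over $A\times[0,1]$. By continuity it separates over $I\times[0,1]$, where $I\subsetneq b\Delta$ is a finite union of disjoint closed arcs containing $A$ in its interior.

\smallskip\noindent
{\em Step 4: The second component.}
Let $bI$ be the set of endpoints of $I$. Restrict $v$ to $F^{-1}(\Delta)$, extend it as a constant along each arc lying over $bI\times[0,1]$, and approximate the result by $v_1\in\Re\Oscr(M)$. Since $v$ separates over $b\Delta\setminus\mathring I$, we may arrange that $v_1$ separates over the compact set
\[
	C=(b\Delta\setminus\mathring I)\cup\big(bI\times[0,1]\big),
\]
and hence over a neighborhood of $C$.

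The set $Q=(b\Delta\setminus I)\times(0,1]$ is a finite union of rectangles, and its closure is $Q\cup C$. Choose a closed rectangle in each component of $Q$, and let $Q'$ be their union. Take these rectangles so large that $v_1$ separates over $Q\setminus Q'$.

\smallskip\noindent
{\em Step 5: The first component on the rectangles.}
The compact sets $L=\Delta\cup(I\times[0,1])$ and $Q'$ are disjoint, and their union has connected complement in $\C$. The preimage of each rectangle of $Q'$ is a disjoint union of copies of it. Define a function to be $u_1$ on $F^{-1}(L)$ and to be a different constant on each of these copies. Approximate it by $u_2\in\Re\Oscr(M)$, and set $w=(u_2,v_1)$.

If the approximations are close enough, the following hold:
\begin{itemize}
\item over $\Delta$, the function $w$ is a lift homotopic to $w_1$, by Lemma \ref{lem:lifts}(a);
\item over $I\times[0,1]$ and over $Q'$, the component $u_2$ separates;
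\item over $Q\setminus Q'$, the component $v_1$ separates.
\end{itemize}
These sets cover $\ol\D$, so $w$ is a lift of $F$. It is homotopic to $w_0$ through lifts over $\Delta$. Lemma \ref{lem:lifts}(b) gives $[F,w]=[F,w_0]$.

The real and imaginary parts of $w$ lie in $\Re\Oscr(M)$, so $w=a+\bar b$ with $a,b\in\Oscr(M)$. At each critical point $dw=dw_0$, which is $d\zeta$ or $d\bar\zeta$. This proves (ii).
\end{proof}

\section{From harmonic lifts to conformal minimal embeddings}\label{sec:minimal}

The map $(F,\epsilon w)$ is a harmonic embedding, and it fails to satisfy \eqref{eq:null} only by the term $\epsilon^2\,da\,db$. We correct this by adding an antiholomorphic term to $F$. Property (ii) of Proposition \ref{prop:harmonic} ensures that the correction has no poles.

\begin{proposition}\label{prop:minimal}
Let $F\colon M\to\ol\D$ be a holomorphic simple covering of degree at least $l$. Let $w=a+\bar b$ be a lift as in Proposition \ref{prop:harmonic}, and let $r\ge2$. Then for all small $\epsilon>0$ there is a neat conformal minimal embedding $X_\epsilon\colon M\to\ol\B$ of class $\Cscr^r(M)$ in the class $[F,w]$. Moreover, $X_\epsilon\to(F,0)$ in $\Cscr^r(M)$ as $\epsilon\to0$.
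\end{proposition}

\begin{proof}
Let $\gamma_1,\dots,\gamma_l\subset\mathring M$ be a homology basis. Choose $1$-forms $\theta_1,\dots,\theta_l$, holomorphic near $M$, with $\int_{\gamma_i}\theta_j=\delta_{ij}$. For small $\varphi\in\Ascr^{r,\alpha}(M)$ and small $c\in\C^l$ set
\[
	\omega=dF+d\varphi+\sum_{j=1}^l c_j\theta_j .
\]

\smallskip\noindent
{\em Step 1: Following the critical points.}
The zeros $q_1,\dots,q_k$ of $dF$ are simple and lie in $\mathring M$. Hence $\omega$ has exactly $k$ zeros $q_i(\omega)$. They are simple, close to the $q_i$, and depend holomorphically on $(\varphi,c)$.

Let $N$ be the set of indices $i$ with $da(q_i)=0$. Choose $p_i\in\Oscr(M)$ such that $dp_i(q_i)\ne0$ and $dp_i(q_j)=0$ for $j\ne i$. Put
\[
	a_\omega=a+\sum_{i\in N}s_ip_i,\qquad b_\omega=b+\sum_{i\notin N}s_ip_i,
\]
where the numbers $s_i$ are determined by the conditions
\[
	da_\omega(q_i(\omega))=0\quad(i\in N),\qquad db_\omega(q_i(\omega))=0\quad(i\notin N).
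\]
For $\omega=dF$ this linear system has an invertible diagonal matrix and, by (ii), the solution $s=0$. So the $s_i$ are holomorphic functions of $(\varphi,c)$ near the origin, vanishing there.

By construction,
\begin{equation}\label{eq:eta}
	\eta_\omega=-\frac{da_\omega\,db_\omega}{\omega}
\end{equation}
is a holomorphic $1$-form of class $\Cscr^{r-1,\alpha}(M)$. It depends holomorphically on $(\varphi,c)$ in this norm. Indeed, this is clear on a fixed collar of $bM$ where $\omega$ has no zeros. On the rest of $M$ it follows from the maximum principle and the Cauchy estimates.

\smallskip\noindent
{\em Step 2: Closing the periods.}
By the implicit function theorem, the equations
\[
	c_j+\epsilon^2\,\ol{\int_{\gamma_j}\eta_\omega}=0,\qquad j=1,\dots,l,
\]
have a smooth solution $c=c(\varphi,\epsilon)$ for small $\varphi$ and small real $\epsilon$, with $c(\varphi,0)=0$. With this value of $c$, the closed form $\sum_j c_j\theta_j+\epsilon^2\,\ol{\eta_\omega}$ is exact. Fix $x_0\in M$ and define
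\[
	Z(x)=F(x)+\varphi(x)+\int_{x_0}^x\Big(\sum_{j=1}^l c_j\theta_j+\epsilon^2\,\ol{\eta_\omega}\Big),
	\qquad W=a_\omega+\ol{b_\omega}.
\]
These are harmonic functions of class $\Cscr^{r,\alpha}(M)$ which depend smoothly on $(\varphi,\epsilon)$. We have
\[
	\di Z=\omega,\qquad \di\ol Z=\epsilon^2\eta_\omega,\qquad \di W=da_\omega,\qquad \di\ol W=db_\omega .
\]
By \eqref{eq:eta}, the map $(Z,\epsilon W)$ satisfies the conformality equation \eqref{eq:null}.

\smallskip\noindent
{\em Step 3: The boundary condition.}
Consider the smooth map
\[
	\Phi(\varphi,\epsilon)=\big(|Z|^2+\epsilon^2|W|^2-1\big)\big|_{bM}\in\Cscr^{r,\alpha}(bM,\R).
\]
Since $Z=F+\varphi$ when $\epsilon=0$, we have $\Phi(0,0)=0$, and the partial differential in $\varphi$ at the origin is $\varphi\mapsto2\Re(\ol F\varphi)$. The winding number of $F$ along $bM$ is its degree, which is at least $l$. By Theorem \ref{th:RH}, the differential is surjective and its kernel is complemented. Hence there is a smooth curve $\varphi(\epsilon)$ with $\varphi(0)=0$ and $\Phi(\varphi(\epsilon),\epsilon)=0$.

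Let $Z_\epsilon$ and $W_\epsilon$ be the corresponding functions, and put
\[
	X_\epsilon=(Z_\epsilon,\epsilon W_\epsilon).
\]

\smallskip\noindent
{\em Step 4: Embeddedness and the isotopy class.}
As $\epsilon\to0$, the map $(Z_\epsilon,W_\epsilon)$ converges in $\Cscr^r(M)$ to the embedding $(F,w)$. So it is an embedding for small $\epsilon$. For $\epsilon>0$ the map $X_\epsilon$ differs from it by an invertible linear transformation, and is therefore an embedding too. It is conformal and minimal by Step 2, and it converges to $(F,0)$.

The function $|X_\epsilon|^2$ is strictly subharmonic and equals $1$ on $bM$. By the maximum principle and the Hopf lemma, $X_\epsilon$ is a neat embedding into $\ol\B$.

Finally, the maps
\[
	Y_\epsilon=\frac{(Z_\epsilon,W_\epsilon)}{\sqrt{1-\epsilon^2|W_\epsilon|^2}},\qquad \epsilon\ge0\text{ small},
\]
form a continuous family with $Y_0=(F,w)$. For $\epsilon>0$, formula \eqref{eq:Theta} shows that $Y_\epsilon$ is obtained from $\Theta^{-1}\circ X_\epsilon$ by dividing the second component by $\epsilon$. Thus every $Y_\epsilon$ is a neat embedding into $\ol\D\times\C$, and $X_\epsilon$ is isotopic to $\Theta\circ Y_\epsilon$. It follows that $X_\epsilon$ lies in the class $[F,w]$.
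\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $e$ be a ribbon embedding. By Proposition \ref{prop:cover}, it lies in a class $[F,w_0]$ with $F$ a holomorphic simple covering of degree at least $l$. Proposition \ref{prop:harmonic} replaces $w_0$ by a harmonic lift without changing the class. Proposition \ref{prop:minimal} then gives a neat conformal minimal embedding of class $\Cscr^r(M)$ isotopic to $e$.

Conversely, let $X$ be a neat conformal minimal embedding of class $\Cscr^2(M)$. The Laplacian of $|X|^2$ equals $2|\nabla X|^2$, which is positive on $M$. Approximate $X$ in $\Cscr^2(M)$ by a smooth neat embedding $e$ for which $|e|^2$ is a Morse function. If the approximation is close, then $e$ is isotopic to $X$ and $|e|^2$ still has positive Laplacian. So $|e|^2$ has no interior local maximum, and $X$ is ribbon.
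\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:knots}]
The surface $M$ embeds smoothly in the sphere $b\B$. Pushing its interior into $\B$ gives a ribbon embedding, so the first assertion follows from Theorem \ref{th:main}.

The genus of a ribbon surface can be raised by one without changing its boundary knot: take the boundary connected sum with a pushed-in Seifert surface of genus one for the unknot. Hence a knot bounds a ribbon surface of genus $g$ exactly when $g$ is at least its ribbon genus. Theorem \ref{th:main} now gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
Choose a compact bordered Riemann surface $M'$ which contains $M$ in its interior as a core. We may approximate $f$ in $\Cscr^r(M)$ by functions holomorphic near $M$, and then by functions in $\Oscr(M')$. After rescaling, we may therefore assume that $f\in\Oscr(M')$ and $|f|<1$ on $M'$.

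Lemma \ref{lem:inner} gives a holomorphic simple covering $F\colon M'\to\ol\D$ of degree at least $l$ which is as close to $f$ in $\Cscr^r(M)$ as we wish. By Theorem \ref{th:Rudolph}(b), it has a lift. Propositions \ref{prop:harmonic} and \ref{prop:minimal} give conformal minimal embeddings of $M'$ converging to $(F,0)$ in $\Cscr^r(M')$. Their restrictions to $M$ are the required approximations.
\end{proof}

\end{document}
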